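\documentclass{amsart}
\usepackage{amssymb,mathtools,enumitem}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim}{Claim}

\newcommand{\B}{\mathsf B}
\newcommand{\pica}{\Pi^1_1\text{-}\mathsf{CA}_0}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\ins}{\operatorname{ins}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{Bar induction and the hypergraph minor theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Graph Minors series of Robertson and Seymour ends with the theorem that finite hypergraphs are well quasi ordered. We determine the strength of this theorem. The maximal order type is $\psi_0(\Omega_\omega^\omega)$, and the theorem is equivalent to $\Pi^1_1$-reflection for $\Pi^1_1$-comprehension with $\Pi^1_2$-bar induction. Hence it is unprovable in this theory, which does prove the graph minor theorem. Earlier work had placed the ordinal between $\psi_0(\Omega_\omega)$ and $\psi_0(\Omega_\omega^{\omega^\omega})$.
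\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

A sequence $q_0,q_1,\ldots$ in a quasi order is bad if $q_i\leq q_j$ fails for all $i<j$. In a well quasi order (wqo), all bad sequences are finite. The rank of the tree of bad sequences is then equal to the maximal order type of a linear extension~\cite{dJP,KT}. This ordinal links combinatorics to proof theory. For example, M.~Rathjen and A.~Weiermann~\cite{RW} have used it to show that Kruskal's theorem is equivalent to a reflection principle for $\Pi^1_2$-bar induction. Trees with H.~Friedman's gap condition reach the ordinal $\psi_0(\Omega_\omega)$ of $\Pi^1_1$-comprehension~\cite{Simpson85}. Friedman, N.~Robertson and P.~Seymour~\cite{FRS} have coded these trees by graphs of bounded tree-width, so that the graph minor theorem is unprovable in $\pica$.

The collapsing functions $\psi_n$ are due to W.~Buchholz~\cite{Buchholz86}. They are the model for the well ordering principles by which A.~Freund and Rathjen~\cite{FR} characterize iterated $\Pi^1_1$-comprehension. A central motive of that work is to connect such constructions with core mathematics. One would thus like to know how much collapsing is needed for theorems that were found without any logical purpose. The Graph Minors series~\cite{GM} is the obvious test case. M.~Krombholz and Rathjen~\cite{Krombholz,KR} have shown that its results are provable in $\pica$ with $\Pi^1_2$-bar induction and $\Pi^1_3$-induction, a theory for which they announce the ordinal $\psi_0(\Omega_\omega^{\omega^\omega})$. They ask whether the nested transfinite inductions in the proofs are necessary. We answer this question for the main theorem of the last paper in the series, which concerns the following relation.

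\begin{definition}\label{def:minor}
A hypergraph has finitely many vertices and edges, where each edge is incident with some set of vertices. Its skeleton is the graph in which two vertices are adjacent if they lie in a common edge. We call $H$ a minor of $G$ if there are an injection $\eta$ from the edges of $H$ to those of $G$ and disjoint non-empty `branch sets' $\eta(v)$ for the vertices of $H$, each connected in the skeleton of $G$, such that $\eta(e)$ meets $\eta(v)$ whenever $v$ lies in $e$.
\end{definition}

Robertson and Seymour speak of a `collapse' of $G$ to $H$, a word that we reserve for ordinals. In \cite[XXIII]{GM} they prove that hypergraphs are well quasi ordered by this relation. We call this the \emph{hypergraph minor theorem}. It implies both the graph minor theorem and Nash-Williams' immersion conjecture. To state our result, we recall the relevant ordinals, in the version that includes the Veblen function $\varphi$ (see~\cite{Buchholz92,Pohlers}).

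\begin{definition}
Put $\Omega_0:=0$ and $\Omega_n:=\aleph_n$ for $0<n\leq\omega$. For $n<\omega$, let $C_n(\alpha)$ be the closure of $\Omega_n\cup\{\Omega_j\,|\,j\leq\omega\}$ under $+$, $\varphi$ and the restrictions $\psi_j\!\restriction\!\alpha$ with $j<\omega$. Let $\psi_n(\alpha)$ be the least ordinal outside of $C_n(\alpha)$.
\end{definition}

\begin{theorem}\label{thm:order-type}
The maximal order type of hypergraphs under the minor relation is equal to $\psi_0(\Omega_\omega^\omega)$.
\end{theorem}

Let $\B$ be the extension of $\pica$ by $\Pi^1_2$-bar induction, i.\,e., by induction for $\Pi^1_2$-formulas along any well founded relation on $\mathbb N$. For background on reverse mathematics we refer to~\cite{Simpson09}. Within formal theories, ordinals are given by the usual primitive recursive notations.

\begin{theorem}\label{thm:main}
The following are equivalent over $\mathsf{ATR}_0$:
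\begin{enumerate}[label=(\roman*)]
\item the hypergraph minor theorem,
\item the order $\psi_0(\Omega_\omega^\omega)$ is well founded,
\item uniform $\Pi^1_1$-reflection for $\B$, i.\,e., each numerical instance of a $\Pi^1_1$-formula is true if it is provable in $\B$.
\end{enumerate}
\end{theorem}

This is the exact analogue of the result on Kruskal's theorem, with $\Pi^1_1$-comprehension added. It also separates hypergraphs from graphs.

\begin{corollary}\label{cor:separate}
The hypergraph minor theorem is unprovable in $\B$. On the other hand, $\B$ proves the graph minor theorem, even with labels from an arbitrary wqo on vertices and edges.
\end{corollary}

We will quote some theorems about finite graphs from papers VII, IX--XIV and XVI of~\cite{GM}. These are arithmetical statements, whose proofs can be carried out in $\mathsf{ACA}_0$ by \cite[Section~2]{KR}. Our own arguments about individual finite hypergraphs are of the same elementary kind. For Theorem~\ref{thm:order-type}, only the truth of these statements matters. None of them is needed for the unprovability result.

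The lower bound is proved in Section~\ref{sect:lower}. As in~\cite{FRS}, the index $n$ of a term $\psi_n\alpha$ is coded by the size of a separator. The new observation is that an edge with $i+1$ vertices cannot be imitated by a part of a hypergraph that is attached along $i$ vertices and a fixed set of further ones, however large that part is. This allows us to nest gap conditions with more and more labels. Each additional vertex in an edge accounts for one more factor $\Omega_\omega$.

Sections~\ref{sect:tangles} to~\ref{sect:bar} show that $\B$ proves the hypergraph minor theorem for each fixed excluded minor. The strategy is that of Robertson and Seymour: reduce to a single tangle \cite[IV, XVIII]{GM}, make the vortices linked \cite[XVII, XX]{GM}, and argue by induction on labels \cite[XIX, XXIII]{GM}. The upper bound in~\cite{KR} does not suffice for us, as it involves $\Pi^1_3$-induction. We thus give our own version of the argument, which quotes no wqo theorem from the series. In Section~\ref{sect:analysis} we bound the ordinal of $\B$ by $\psi_0(\Omega_\omega^\omega)$, based on Buchholz' operator controlled derivations~\cite{Buchholz92}. This value is stated without proof in~\cite{KR}. Section~\ref{sect:conclude} assembles the proofs of the results above.

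\section{From collapsing functions to hypergraphs}\label{sect:lower}

In this section, we fix $p\geq 1$ and code the ordinals below $\psi_0(\Omega_\omega^p)$ by hypergraphs with edges of size $2$ and $p+2$.

By a term we mean an element of $C_0(\Omega_\omega^{p+1})\cap\Omega_\omega$, given by its normal form. The latter is $\Omega_n$ or $a+b$ or $\varphi ab$ or $\psi_n\alpha$ with $\alpha\in C_n(\alpha)$. In the last case we write
\begin{equation*}
\alpha=\Omega_\omega^p\cdot a_p+\ldots+\Omega_\omega\cdot a_1+a_0\quad\text{with}\quad a_j<\Omega_\omega,
\end{equation*}
and we regard the $a_j$ as the immediate subterms. Put $a_{p+1}:=0$. The coefficients of $\beta$ and $\alpha'$ are called $b_j$ and $a_j'$. The level $\lev(s)$ is the $n$ with $\Omega_n\leq s<\Omega_{n+1}$. We use some standard facts (see~\cite{Buchholz86,Pohlers}). The functions $+,\varphi$ and $\psi_n$ are weakly increasing. If $\psi_n\alpha$ is a normal form, then so is $\psi_l\alpha$ for $l\geq n$. Finally, let $u$ be a proper subterm of $s$, such that all terms on the path from $s$ to $u$ have level at least $n$. Then we have
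\begin{equation}\label{eq:gap}
\lev(u)=n\ \Rightarrow\ u\leq s,\qquad\qquad s=\psi_n\alpha\text{ and }u=\psi_l\beta\ \Rightarrow\ \beta<\alpha.
\end{equation}

Our construction passes through graphs that still have terms attached to them. These terms are removed step by step.

\begin{definition}
We fix flags $\mathsf c_j$ for $0\leq j\leq p$ and $\mathsf h_j$ for $1\leq j\leq p+1$, both of arity $j+1$, as well as flags $\mathsf{par},+_0,+_1,\varphi_0,\varphi_1$ of arity one. A marked graph is a graph with a set of marks $(\kappa,a,e)$, where $\kappa$ is a flag, the `value' $a$ is a term, and $e$ is a clique whose size is the arity of $\kappa$. We write $S\preceq S'$ if $S$ is a minor of $S'$ by branch sets with the following property: each mark $(\kappa,a,e)$ of $S$ is matched by a mark $(\kappa,a',e')$ of $S'$, in the sense that $a\leq a'$ and $e'$ meets the branch set of each vertex in $e$.
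\end{definition}

\begin{definition}\label{def:S}
For each term $\psi_k\alpha$ and $i\leq p+1$ we define a marked graph $S_i(k,\alpha)$, by recursion on the length of $\alpha$ and side recursion on $i$. Let $S_0(k,\alpha)$ be a clique on $p+1$ vertices, with one mark of flag $\mathsf c_j$ and value $a_j$ for each $j\leq p$. For $i>0$ we put
\begin{equation*}
N:=\max\{k,\lev(a_{i-1})\}\qquad\text{and}\qquad W:=N+3p+10.
\end{equation*}
A term $s$ of level below $k$ is called a parameter. Its body $P(s)$ is a single vertex with a mark of flag $\mathsf{par}$ and value $s$. The other terms have the following bodies:
\begin{enumerate}[label=(\roman*)]
\item $P(\Omega_n)$ is a single vertex without marks.
\item $P(a+b)$ is a single vertex with two marks, of flags $+_0,+_1$ and values $a,b$. The definition of $P(\varphi ab)$ is analogous.
\item $P(\psi_n\beta):=S_j(N+1,\beta)$ for the largest $j\geq i$ with $b_j\neq a_j$, where we take $j:=i-1$ if there is no such index.
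\end{enumerate}
We now build a tree of term nodes and gates. The root is a term node with value $\psi_k\alpha$. A term node with value $s$ owns $2^{W^2+W}$ disjoint copies of $P(s)$. Unless $s$ is a parameter, each mark $(\kappa,a,e)$ of arity at most $i$ in each copy is erased and gives rise to a child. This child is a gate, and its only child is a term node with value $a$.

A term node $x$ with value $s$ has weight $w(x):=\max\{\lev(s)+1,k\}$. The weight of a gate is a number strictly between $N+p+2$ and $W$ that codes its flag. Each node $x$ receives a `hub' $U_x$, which is a new clique of size $2^{W^2+W-w(x)}$. All its subsets of size $i+1$ are marked with flag $\mathsf h_i$ and value $a_i$. Let $V_x$ consist of $U_x$ and the bodies that $x$ owns. For the root we put $A_x:=\emptyset$. If $x$ has parent $y$, we choose $A_x\subseteq V_y$ of size $w(x)$. For a gate, $A_x$ consists of the clique $e$ and vertices of $U_y$. For a term node it is contained in $U_y$. To obtain $S_i(k,\alpha)$, take the union of all $V_x$ and join each vertex of $U_x$ to all other vertices of $V_x\cup A_x$.
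\end{definition}

The following is verified along with the recursion, and shows that it terminates.

\begin{lemma}\label{lem:marks}
The graph $S_i(k,\alpha)$ is finite and connected. Its term nodes have level at most $N$, and we have $\beta\leq\alpha$ whenever clause~(iii) is used. Furthermore:
\begin{enumerate}[label=(\alph*)]
\item Each mark has flag $\mathsf{par}$ and a value of level below $k$, or it has flag $\mathsf c_j$ or $\mathsf h_j$ with $j\geq i$ and value at most $a_j$.
\item The flag $\mathsf c_j$ occurs with value $a_j$ whenever $i\leq j\leq p$. The flag $\mathsf h_j$ occurs with value $a_j$ only for $j=i$, and only in the hubs $U_x$.
\item For all flags but $\mathsf h_{p+1}$, the value is a proper subterm of $\psi_k\alpha$, and all terms strictly in between have level at least $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume $i>0$ and descend through the tree. By (c) for the bodies, each term node is a subterm of the root that is reached through terms of level at least~$k$. So (\ref{eq:gap}) yields $\beta\leq\alpha$, where $\beta$ is shorter than $\alpha$ except at the root. If clause~(iii) has $j\geq i$, we get $b_j<a_j$, and only marks with flag $\mathsf{par}$ are erased. If it has $j=i-1$, we also erase marks with flags $\mathsf c_{i-1}$ and $\mathsf h_{i-1}$, whose values are at most $b_{i-1}\leq a_{i-1}$. In both cases, the new nodes have level at most $N$. Claims (a) to~(c) are inherited from the bodies. The marks required in (b) come from the body $S_{i-1}(N+1,\alpha)$ of the root.
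\end{proof}

The next result is the core of our lower bound.

\begin{proposition}\label{prop:reflect}
From $S_i(k,\alpha)\preceq S_i(k,\alpha')$ we get $\alpha\leq\alpha'$.
\end{proposition}
\begin{proof}
We argue by induction along the recursion that defines $S_i(k,\alpha)$. The previous lemma yields $a_j\leq a_j'$ for $j\geq i$. We are done if $i=0$ or if one of these inequalities is strict. So assume $i>0$ and $a_j=a_j'$ for $j\geq i$. From $N<N'$ we would get $a_{i-1}<a_{i-1}'$. Thus we may also assume $N\geq N'$.

Call $V_x\cup A_x$ the bag of $x$. The bags form a tree-decomposition, in which $A_x$ is the intersection of the bags of $x$ and its parent. Consider a node $x$ on the left. For any $z$ on the right, some vertex of $U_x$ has a branch set that avoids $A_z$. This vertex is adjacent to the entire bag of $x$. Hence no branch set from that bag lies strictly on the other side of $A_z$. By orienting the edges of the tree accordingly, we find a node $h(x)$ whose bag meets all branch sets from the bag of $x$. We record two observations.
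\begin{enumerate}[label=(\Alph*)]
\item If $y$ is a child of $x$ and the edge above $z$ lies between $h(x)$ and $h(y)$, then all branch sets from $A_y$ meet $A_z$. In particular we have $w(y)\leq w(z)$.
\item Consider a mark of arity above $i$ whose branch sets meet the bag of $z$ but avoid $U_z\cup A_z$. Then any matching mark lies in a body of $z$.
\end{enumerate}
For (B), note that the matching mark lies in some $V_y$. If $y$ is not in the subtree of~$z$, the branch sets meet $A_z$. If $y$ is strictly below $z$, they all meet $A_g\backslash U_z$ for one child $g$ of $z$. But this set has at most $i$ elements.

By Lemma~\ref{lem:marks}(b), the marks in $U_x$ are not matched within bodies. So (B) shows that at most $i$ branch sets from $U_x$ avoid $U_{h(x)}\cup A_{h(x)}$. Hence all but $2W$ of them meet $U_{h(x)}$. Since hubs have sizes that are powers of two, and since $|U_x|>4W$, we get $|U_x|\leq|U_{h(x)}|$. This forces
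\begin{equation}\label{eq:weights}
N=N'\qquad\text{and}\qquad w(h(x))\leq w(x).
\end{equation}
In particular, both sides use the same definition of bodies. Let us show that
\begin{equation}\label{eq:bodies}
P(\psi_n\beta)\preceq P(s')\quad\Rightarrow\quad s'=\psi_{n'}\beta'\text{ is no parameter and }\beta\leq\beta'
\end{equation}
holds for the terms that occur, when $\psi_n\beta$ is no parameter. Because of the flag $\mathsf c_p$, the premise has the form $S_j(N+1,\beta)\preceq S_{j'}(N+1,\beta')$. For $j=j'$ we use the induction hypothesis. For $j>j'$ we have $b_j<a_j=b_j'$, while the higher coefficients agree. The case $j<j'$ is impossible by Lemma~\ref{lem:marks}, as it yields $b_{j'}=a_{j'}>b'_{j'}$.

\begin{claim}
If $x$ is a term node with value $s$, then $h(x)$ is a term node whose value $s'$ satisfies $P(s)\preceq P(s')$. If we have $w(h(x))=w(x)$, then we get $s\leq s'$.
\end{claim}

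The second part follows from the first, by (\ref{eq:bodies}) and monotonicity. We prove the claim by induction from the leaves. Among the many copies of $P(s)$ at $x$, pick one such that no branch set from this copy or from the sets $V_y$ below it meets $U_{h(x)}\cup A_{h(x)}$. The union of these branch sets is connected and meets the bag of $h(x)$. So $h(x)$ is a term node, and the union lies in a single copy $P'$ of $P(s')$ together with the sets $V_z$ below $P'$. The latter are attached to $P'$ along cliques. By intersecting the branch sets with $P'$, we thus see that $P(s)$ is a minor of $P(s')$.

It remains to match the marks. For arity above $i$ we use (B). If $s$ is a parameter, then (\ref{eq:weights}) shows that $s'$ is one as well, so that there is nothing below $P'$. Now consider an erased mark $(\kappa,a,e)$, with gate $g$ and term node $y$. Since branch sets from $U_g$ meet $U_{h(g)}$, the node $h(g)$ lies below $P'$. Gates are heavier than term nodes. So (A) and (\ref{eq:weights}) show that $h(g)$ is a child of $h(x)$ with the same weight as $g$. It thus arises from a mark $(\kappa,a',e')$. Also by (A), the branch sets from $e$ meet $e'$, and those from $A_g$ exhaust $A_{h(g)}$. Hence the branch sets from $A_y$ avoid $A_{h(g)}$. Together with (\ref{eq:weights}), this places $h(y)$ strictly below $h(g)$. All nodes on the way down have weight at least $w(y)$, and we get $w(h(y))=w(y)$. Let $a''$ be the value of $h(y)$. The induction hypothesis yields $a\leq a''$. We have $a''\leq a'$ by (\ref{eq:gap}), or by comparing levels if $a''$ is a parameter. This proves the claim.

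Finally, apply the claim to the root. By (\ref{eq:bodies}) and Lemma~\ref{lem:marks} we get $\alpha\leq\beta'\leq\alpha'$.
\end{proof}

\begin{theorem}\label{thm:lower}
There is a primitive recursive map $s\mapsto H_p(s)$ from $\psi_0(\Omega_\omega^p)$ to hypergraphs, such that we have $s\leq t$ whenever $H_p(s)$ is a minor of $H_p(t)$.
\end{theorem}
\begin{proof}
Note that $\psi_0(\Omega_\omega^p+s)$ is a normal form. By Lemma~\ref{lem:marks}(a), all marks of $S_{p+1}(0,\Omega_\omega^p+s)$ have flag $\mathsf h_{p+1}$ and value $0$. Let the edges of $H_p(s)$ be the edges of this graph and its marked cliques. A map as in Definition~\ref{def:minor} must send edges of the maximal size $p+2$ to edges of this size. So Proposition~\ref{prop:reflect} applies.
\end{proof}

\section{Minimal bad sequences via tangles}\label{sect:tangles}

Until the end of Section~\ref{sect:bar} we argue in $\B$. In the present section, we locate the badness of a sequence of hypergraphs at one tangle in each member. When we consider a sequence, `bounded' refers to a bound that does not depend on the index.

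\begin{definition}
A rooted hypergraph has a tuple of distinct vertices as roots. Each edge is either plain, as before, or labelled. A labelled edge is a non-empty tuple of distinct vertices with a label from some quasi order. A model of $G$ in $G'$ is a map $\eta$ as in Definition~\ref{def:minor} that preserves the two kinds of edges. For labelled $e$, we demand that $\eta(e)$ has the same arity and a label that is at least as large, and that its $j$-th vertex lies in the branch set of the $j$-th vertex of $e$. The tuples of roots must correspond in the same way. We write $G\leq G'$ if there is a model.
\end{definition}

In any given sequence, labelled edges will have bounded arity and labels in a wqo. We assume that each vertex is a root or lies in an edge, since the number of other vertices can be compared separately. A piece is a set $X\subseteq E=E(G)$ of edges. Its boundary $\partial X$ consists of the vertices in $V(X)$ that are roots or lie in an edge outside of $X$. The other vertices in $V(X)$ are inner, and $f(X):=|\partial X|$ is the order. We regard $X$ as a hypergraph with roots $\partial X$. A family of pieces is \emph{good} if it has bounded order and is a wqo. By the pigeonhole principle, this does not depend on how the roots are enumerated.

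\begin{lemma}\label{lem:glue}
(a) Goodness is preserved when we form disjoint unions of two pieces of one hypergraph, when we identify roots, and when we forget roots.

(b) Assume $Y\subseteq X$ and $f(Y)=f(X)\leq f(W)$ for all $W$ in between. Then each enumeration of $\partial X$ induces one of $\partial Y$ with $Y\leq X$.
\end{lemma}
\begin{proof}
For (a), pass to a subsequence on which the same roots coincide and the parts increase, and take unions of branch sets. For (b), Menger's theorem yields $f(X)$ disjoint paths from $\partial Y$ to $\partial X$ in the skeleton of $X\backslash Y$.
\end{proof}

The following is a form of the lemma on trees from \cite[IV]{GM}, with the proof from~\cite{GGW}. Our point is that $\Sigma^1_2$-induction suffices, which is available in $\B$.

\begin{lemma}\label{lem:trees}
Consider a forest of finite rooted trees, whose nodes are quasi ordered and have bounded ranks in $\mathbb N$. Call a proper descendant $y$ of $x$ visible from $x$ if no node strictly in between has smaller rank than $y$. Assume $y\leq x$ whenever $y$ is visible from $x$ and has the same rank. If the nodes do not form a wqo, there is an infinite bad sequence such that the nodes visible from its members form a wqo.
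\end{lemma}
\begin{proof}
Assume that there is no such sequence. By induction on $j$ we find a set $S$ of nodes with rank at least $j$, such that $S$ is no wqo, while the nodes outside of $S$ that are visible from $S$ form a wqo. This is a $\Sigma^1_2$-statement, which is absurd for large $j$. In the step, let $M$ consist of the nodes in $S$ with rank $j$. If $M$ is a wqo, pass to $S\backslash M$. Otherwise, $\Pi^1_1$-comprehension yields a bad sequence $(x_i)$ in $M$ that is minimal with respect to the size of subtrees (see~\cite{Marcone}). Let $S'$ consist of the proper descendants in $S$ of some $x_i$ with no rank below $j$ in between. By the usual argument of Nash-Williams, $S'\cap M$ is a wqo. Any node of $S$ that is visible from $S'$ or from some $x_i$ lies in $S'$. So $S'$ is no wqo, by our assumption, and we pass to $S'\backslash M$.
\end{proof}

Add an auxiliary edge $e_0$ that contains the roots, and put $E^+:=E\cup\{e_0\}$. By $f(E^+\backslash X):=f(X)$ we get a symmetric and submodular function.

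\begin{definition}
A tangle of order $\theta$ divides the subsets of $E^+$ with order below $\theta$ into small and big ones. Of two complementary sets, exactly one is small. No three small sets cover $E^+$, and no set $\{e\}$ with $e\in E$ is big. In the root tangle $T_0$, the big sets are those that contain $e_0$.

For a set $Z$ of vertices, put $f_Z(X):=|\partial X\cup(Z\cap V(X))|$. A piece $X$ is $Z$-linked if it is small and we have $f_Z(W)\geq f_Z(X)$ for all small pieces $W\supseteq X$.
\end{definition}

Subsets of small sets and unions of two small sets are small, as long as their order is below $\theta$. The function $f_Z$ is submodular. A small piece is $Z$-linked if the vertices counted by $f_Z$ are joined to $Z$ by disjoint paths. We call a big piece tight if no big subset has smaller order.

We quote two results on symmetric submodular functions. If there is no tangle of order $n$, the branch-width is at most $n$ (see~\cite{GGRW}). Furthermore, the branch-width is attained by a linked decomposition~\cite{GGW}. This is a cubic tree with the ground set as leaves, whose edges display sets of order at most $n$, with the following property: for displayed sets $Y\subseteq X$, the minimal order of a set in between is attained by a displayed one.

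\begin{lemma}\label{lem:width}
Consider pieces $C$ of order below $\theta$. Assume that each comes with a laminar family of subsets, each tight for some tangle of order $\theta$, and that any such tangle for which $C$ is big has a big set in this family. If the union of these families is good, then the pieces $C$ form a good family.
\end{lemma}
\begin{proof}
Partition $E^+$ into atoms: the maximal sets in the family, the remaining edges of $C$, and $E^+\backslash C$. A remaining edge has order below $\theta$, since otherwise the sets that contain it would be the big sets of a tangle. So the atoms in $C$ form a good family.

Let $D$ be tight for $T_D$. For any $W$, one of $D\cap W$ and $D\backslash W$ has order at least $f(D)$. By submodularity, $W\cup D$ or $W\backslash D$ has order at most $f(W)$. For $f(W)<\theta$ we can take the first if $W$ is big for $T_D$, and the second otherwise. Do this for each tight atom, and add or remove $E^+\backslash C$ according to whether $e_0\in W$. This yields a union $W^*$ of atoms with order below $2\theta$. The map $W\mapsto W^*$ preserves complements and covers by three sets. So a tangle of order $2\theta$ on the atoms, in which single atoms are small, would induce a tangle of order $\theta$ for which $C$ is big and the entire family is small. Hence the atoms have a linked decomposition of bounded width.

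Root it at $E^+\backslash C$. By the uncrossing above, it is also linked with respect to sets that split atoms. Enumerate the boundaries from the root downwards, using Lemma~\ref{lem:glue}(b). Then Lemma~\ref{lem:trees} applies, with $f$ as the rank. A bad sequence of displayed sets with good children would contradict Lemma~\ref{lem:glue}(a).
\end{proof}

We now prove the main result of this section (cf.~\cite[XVIII and XX]{GM}).

\begin{proposition}\label{prop:tangle}
Let $r\leq c$ and $\theta\geq 3(c+1)^2$. Consider an infinite bad sequence $(G_i)$ with $r$ roots each. Assume that the pieces of order below $r$ whose boundary is joined to the roots by disjoint paths form a good family. After passing to a subsequence, we find tangles $T_i\neq T_0$ of order $\theta$ in $G_i$ with the following properties:
\begin{enumerate}[label=(\alph*)]
\item No piece of order below $r$ is big.
\item For any sets $Z_i$ of at most $c$ vertices that contain the roots, there are pieces $B_i$ of order at most $c+c^2$, no infinitely many of which form a good family, such that the pieces $X\cap B_i$ for $Z_i$-linked $X$ with $f(X)\leq c$ form a good family. If $G_i$ is connected and $r>0$, each component of $E(G_i)\backslash B_i$ meets $Z_i$.
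\end{enumerate}
\end{proposition}
\begin{proof}
We first recall the tree of tangles \cite[X]{GM} in one hypergraph. Give the edges in $E$ the weights $1/2,1/4,\ldots$, and let $f^*(X)=f^*(E^+\backslash X)$ be $f(X)$ plus the weight of $X\subseteq E$. This function is submodular, and injective on pieces. Call two tangles of order $\theta$ equivalent if they agree on sets of order at most $c$. Otherwise, let $D(T,T')$ be the $f^*$-minimal piece on which they disagree.

The family $\mathcal N$ of these pieces is laminar. Indeed, assume that $X,Y\in\mathcal N$ cross, with $f^*(X)<f^*(Y)$. The tangles that define $Y$ agree on $X$. Let $X'$ be the side of $X$ that is big for both. They disagree on $X'\cap Y$ and on $X'\backslash Y$, so that both sets have larger $f^*$-value than $Y$. By submodularity, $Y$ splits the other side of $X$ into two sets with smaller $f^*$-value than $X$. The tangles that define $X$ disagree on one of these, which is impossible.

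Say that a tangle sits at its smallest big set in $\mathcal N\cup\{E^+\}$. Inequivalent tangles sit at different sets. With $n$ equivalence classes we have $|\mathcal N|<n$, by induction, since the $f^*$-least member splits the classes into two groups and serves all pairs across. So some tangle sits at each member. Given $Y\subseteq W\subseteq X$ with $Y,X\in\mathcal N$ and $f(W)\leq c$, the tangles at $Y$ and at the parent of $X$ disagree on $W$. Hence some member of $\mathcal N$ between $Y$ and $X$ has order at most $f(W)$. Thus Lemma~\ref{lem:trees} applies to $\mathcal N$, as in the previous proof.

Let $\mathcal N'$ consist of the members of $\mathcal N$ that lie in no piece of order below $r$. Each $D(T_0,T')$ lies in $\mathcal N'$ or in the good family from the assumption. If the union of the families $\mathcal N'$ were good, then Lemma~\ref{lem:width} with $C=E(G_i)$ would contradict the badness of $(G_i)$. So on a subsequence, Lemma~\ref{lem:trees} yields a bad sequence of sets $A_i\in\mathcal N'$ whose visible descendants in $\mathcal N'$ form a good family. Let $T_i$ sit at $A_i$. We now omit the index. Claim (a) holds since $D(T_0,T)$ contains $A$.

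Let $\mathcal D$ consist of the sets $D(T,T')$ for which $A$ is big in $T'$. Such a set is visible from $A$, small for $T$ and tight for $T'$. It is connected, by minimality. If it does not lie in $\mathcal N'$, it is equal to $D(T_0,T')$. So the families $\mathcal D$ have a good union. Let $Y$ be the union of all members of $\mathcal D$ with an inner vertex in $Z$. At most $c$ of them are maximal. Put $B:=A\backslash Y$. By Lemma~\ref{lem:glue}(a), the pieces $Y$ form a good family, and no infinitely many $B$ do.

Now let $X$ be $Z$-linked with $f(X)\leq c$, and let $X\cap B$ be big for $T'$. Then $D:=D(T,T')$ lies in $\mathcal D$ and is not contained in $Y$. So $D$ has no inner vertex in $Z$, and laminarity yields $D\subseteq B$. From $f_Z(X\cup D)\geq f_Z(X)$ we get
\begin{equation*}
f(X\cap D)\leq f_Z(X\cap D)\leq f_Z(D)=f(D).
\end{equation*}
As $T$ and $T'$ disagree on $X\cap D$, this yields $D\subseteq X\cap B$. Hence Lemma~\ref{lem:width} applies.

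For the last claim, it suffices to show that each component $K$ of $E\backslash A$ contains a root. Otherwise we have $f(A\cup K)=f(A)-f(K)<f(A)$. The two tangles that define $A$ will then agree on $A\cup K$ and disagree on $K$. This yields $f(K)\geq f(A)$ and $f(A\cup K)=0$, which is impossible in a connected hypergraph with a root.
\end{proof}

\section{From vortices to frames}\label{sect:frames}

A frame describes a hypergraph by a simpler one, whose edges stand for pieces. We first show that models lift from frames. We then construct frames on surfaces.

\begin{definition}
A frame for $G$ consists of the following data:
\begin{itemize}
\item a set $Z$ of vertices that contains the roots of $G$,
\item a hypergraph $F$ with $V(F)\subseteq V(G)$ and roots $V(F)\cap Z$, whose edges are tuples, and a partition of $E(G)$ into `boxes' $X_e$ for $e\in E(F)$ and $X_*$,
\item disjoint directed paths of binary edges in $F$, which we call rails,
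\item for each rail $e_1,\ldots,e_l$ a tuple of `strands', i.\,e., of paths in the skeleton of $G$ that are cut into consecutive, possibly trivial subpaths in $X_{e_1},\ldots,X_{e_l}$.
\end{itemize}
The ports of $e$ are its vertices and the ends of its subpaths. We demand:
\begin{enumerate}[label=(F\arabic*)]
\item We have $\partial X_*\subseteq Z$, and $\partial X_e\backslash Z$ consists of ports of $e$. A port outside of $Z$ lies only in boxes of edges for which it is a port.
\item Rails and strands meet $Z$ precisely in their ends. Apart from these ends, the strands avoid each other and $V(F)$.
\item Any disjoint connected sets in the skeleton of $F$, with at most one root each, extend to disjoint connected subgraphs of the skeleton of $G$. These use only boxes of edges with two vertices in one set, and their new vertices avoid $Z$, $V(F)$ and the strands.
\end{enumerate}
Edges that lie on no rail are ordinary. An ordinary edge $e$ may be declared original if it is a labelled edge of $G$ with $X_e=\{e\}$. The size of the frame is a bound on $|Z|$, the arities, the orders of the boxes, and the numbers of rails and strands.
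\end{definition}

A frame can be \emph{refined} so that a given vertex $x$ lies in $Z$. If $x$ is no port but lies in an ordinary box, move the content of this box to $X_*$, keep the edge, and treat its vertices in the same way as $x$. If $x$ lies on a rail or strand, dissolve the at most two rail edges in which that path has an edge at $x$. If it is any other vertex in the box of a rail edge, dissolve this edge. Here, to dissolve an edge means to delete it, to move its box to $X_*$, and to add its ports to $Z$. Finally add $x$ to $Z$. The size remains bounded.

\begin{lemma}\label{lem:lift}
Consider hypergraphs $G_i$ with frames of bounded size and pieces $B_i$ of bounded order. Assume that the pieces $X\cap B_i$ for the non-original boxes $X$ form a good family. Refine the frames to get $\partial B_i\subseteq Z_i$. Let $F_i^*$ result from $F_i$ by deleting the original edges outside of $B_i$. Label each non-original edge $e$ by $X_e\cap B_i$ and its `pattern', which tells us on which rail $e$ lies, and which of its ports, the roots of this piece and the members of $Z_i$ coincide.

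The new labels form a wqo, where patterns are compared by equality. On a subsequence, we have $B_i\leq B_j$ whenever $i<j$ and $F_i^*$ has a model in $F_j^*$ that preserves the order of edges on each rail.
\end{lemma}
\begin{proof}
There are finitely many patterns. Pass to a subsequence on which the pieces $X_*\cap B_i$ increase, and on which their roots, the sets $\partial B_i$, the roots of $F_i$ and the ends of rails and strands have the same positions in $Z_i$. Consider a model $\eta$ as in the lemma. To each vertex $x$ of $G_i$ that is a port or lies in $Z_i$, we assign a `spine' in $G_j$. It is the union of the following, as far as they apply: the corresponding vertex of $Z_j$; the extension of $\eta(x)$ from (F3); and for each strand through $x$, the part of the corresponding strand between the images of the boxes in which the strand enters and leaves $x$. The last part extends to the end of the strand if there is no such box.

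The spines are connected. They are disjoint by (F2) and (F3), as order and patterns are preserved. Their edges lie in boxes outside of the image of $\eta$. We keep the spine of $x$ only if $x$ is a root of one of the pieces $X\cap B_i$ or lies in an original edge of $F_i^*$. By (F1), it then meets the image of a non-original piece only in the root that corresponds to $x$. So the spines and the models between the pieces combine into a model of $B_i$ in $G_j$, which sends edges into $B_j$. Each branch set contains at most one vertex of $\partial B_j$. Hence its intersection with $V(B_j)$ is connected in the skeleton of $B_j$.
\end{proof}

Let us now recall the required graph theory. Surfaces are closed and connected, and genus means Euler genus. Tangles in graphs orient separations, as in \cite[X]{GM}. A tangle $T\neq T_0$ of order $\theta$ in our sense induces one of order $\lfloor(\theta-r)/3\rfloor$ in the skeleton, where a side is small if the edges within it form a small piece. A set of vertices is free if it lies in no small side of a separation whose order is less than its size. A tangle controls a $K_t$-minor if each branch set meets the big side of each separation of order below $t$.

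A noose for a graph on a surface is a simple closed curve that meets the graph in vertices only. The face-width is the least number of vertices on a non-contractible noose (infinite on the sphere). A tangle of order $\theta$ in a connected graph is respectful if each noose with fewer than $\theta$ vertices bounds a disc that forms the small side, its inside. The radial graph joins each face to its vertices. For a closed radial walk $W$ of length below $2\theta$, let $\ins(W)$ consist of $W$ and the insides of its circuits. The distance between two distinct vertices, edges or faces is half the least length of such a walk with both in $\ins(W)$, or $\theta$ if there is none. This is a metric \cite[XI]{GM}. In (R1) to (R3) we refer to a respectful tangle of order $\theta$. The formulations of (R2), (R3) and (R5) follow \cite{Dvorak,DKMW}.
\begin{enumerate}[label=(R\arabic*)]
\item Each vertex, edge or face has distance $\theta$ from some edge \cite[XI, (8.12)]{GM}.
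\item For $2\leq t\leq\theta-3$, the open ball of radius $t$ around a vertex or face lies in a disc that is contained in the closed ball of radius $t+2$ \cite[XIV, (9.2)]{GM}.
\item For each surface and each $s$ there is a $\rho$ such that the following holds for $\theta\geq\rho$. Take at most $s$ disjoint closed discs, with interiors in faces at pairwise distance at least $\rho$, each of which meets the graph in a free set of at most $s$ vertices. If a partition of all these vertices is realized by disjoint trees in the surface that otherwise avoid the discs, then it is realized by disjoint connected subgraphs \cite[XII, (3.2)]{GM}.
\item For $g>0$ there is a $k_g$ such that any graph with face-width at least $k_g$ on a surface of genus $g$ has a connected subgraph that embeds in no surface of smaller genus (apply \cite[VII, (9.1)]{GM} to a triangulation). We put $k_0:=1$.
\item For each $t$ there is an $a$ with the following property. If a tangle of order at least $a$ in a graph $\Gamma$ controls no $K_t$-minor, then for some $Z$ with $|Z|\leq a$, the graph $\Gamma-Z$ is the union of a graph $\Gamma_0$ on a surface of genus at most $a$ and of subgraphs called vortices. These meet each other only in $\Gamma_0$. Each meets $\Gamma_0$ in vertices $w_1,\ldots,w_l$ that lie in this order on the boundary of a disc, whose interior avoids $\Gamma_0$ and the other discs. At most $a$ vortices are large. They are disjoint and have path-decompositions $(Y_1,\ldots,Y_l)$ with $w_j\in Y_j$ and $|Y_{j-1}\cap Y_j|\leq a$. The others have $l\leq 3$. No vortex contains a big side for the induced tangle of $\Gamma-Z$ \cite[XVI, (3.1) and IX, (8.1)]{GM}.
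\item If a tangle of order above $2s$ controls a $K_{2s}$-minor, then any partition of a free set of at most $s$ vertices is realized by disjoint connected subgraphs \cite[XIII, (5.3)]{GM}.
\end{enumerate}

\begin{lemma}\label{lem:noose}
Given a respectful tangle of order above $|S|$ in $\Gamma$, each component $K$ of $\Gamma-S$ other than the big one lies inside a noose whose vertices are in $S$.
\end{lemma}
\begin{proof}
The faces of the radial graph correspond to the edges of $\Gamma$. Those for the edges at $K$ form a region whose boundary splits into circuits with no vertex of $\Gamma$ outside of $S$. The insides of these circuits avoid the big component. So their sum modulo two is the region rather than its complement. Hence one of them meets and thus contains $K$.
\end{proof}

To \emph{draw} a hypergraph with arities between one and three, we represent its edges by closed discs, with their vertices on the boundary, which meet in common vertices only. The boundaries of these discs form a graph, the outline, to which the notions above refer. Nooses and radial walks can and will be pushed off the interiors of the discs.

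\begin{definition}
A painting is a drawn hypergraph with at least one root, together with disjoint closed discs called cuffs. Each root is joined to a cuff by an arc, its pin. Some binary edges, the rail edges, meet a cuff in a boundary arc without vertices. There are no other contacts with cuffs or pins. We demand:
\begin{enumerate}[label=(P\arabic*)]
\item The rail edges form disjoint paths whose ends are roots.
\item For every other (`ordinary') edge, disjoint paths in the skeleton join all its vertices to roots or to vertices of rail edges.
\end{enumerate}
A frame is drawn if $F$ is a painting whose rail edges are the edges on rails, and each rail runs in order along a cuff of its own. Its size also bounds the genus and the number of cuffs. We write $F^\circ$ for the outline of $F$ without the vertices on rails.
\end{definition}

A refinement of a drawn frame is drawn, with new cuffs for the new roots. The hypergraphs $F_i^*$ from Lemma~\ref{lem:lift} are then paintings, since the paths from (P2) reach a root before they reach a deleted edge. The following explains why we need not keep track of the order on rails.

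\begin{lemma}\label{lem:order}
In Lemma~\ref{lem:lift}, let the frames be drawn on a surface of genus $g$. Assume that no edge is original and that $F_i^\circ$ has face-width at least $k_g$, or that all ordinary edges are original and that it has face-width at least $k_g+f(B_i)$. Then on a subsequence, all models of $F_i^*$ in $F_j^*$ preserve the order on rails.
\end{lemma}
\begin{proof}
Suppose that $e'$ follows $e$ immediately, while $\eta(e')$ precedes $\eta(e)$. The branch sets of the rail yield a path from the start of the corresponding rail to the first vertex of $\eta(e)$. They yield a disjoint path from the second vertex of $\eta(e)$ to the first vertex of $\eta(e')$. Close both paths through the cuff. The resulting curves cross exactly once, so that the first one is non-separating. This is impossible for $g=0$.

For $g>0$, take a subgraph $J_i$ of $F_i^\circ$ as in (R4). In the second case of the lemma, we can ensure that it avoids $\partial B_i$, so that it lies within $B_i$ or avoids $V(B_i)$. We may assume that the same alternative holds for all $i$. Our curve then avoids the branch sets of $J_i$, or it avoids $J_j$. So one of these graphs embeds with smaller genus.
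\end{proof}

The next notion captures what we need from (R5).

\begin{definition}
Given a tangle in $G$, a near-drawing consists of a set $Z$ that contains the roots, a drawn hypergraph $P$, a partition of $E(G)$ into small boxes $X_e$ for $e\in E(P)$ and $X_*$ with $\partial X_*\subseteq Z$, and sets $S_v\subseteq V(G)$ for $v\in V(P)$. Some vertices of $P$ are declared tame, and an edge is tame if all its vertices are. We demand:
\begin{enumerate}[label=(N\arabic*)]
\item If $x\notin Z$ lies in the boxes of two edges, then these are joined by a chain of edges in which neighbours share a vertex $v$ with $x\in S_v$.
\item A tame $v$ is a vertex of $G$ outside of $Z$ with $S_v=\{v\}$. It lies in no other set $S_w$, and it lies in $X_e$ only if it lies in $e$.
\item Two tame vertices of an edge $e$ are joined by a path in $X_e$ whose inner vertices avoid $Z$ and all sets $S_w$.
\end{enumerate}
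Its size is a bound on the genus, on $|Z|$ and on all $|S_v|$.
\end{definition}

By (N1), the tangle induces one in $P$, where a set of edges is small if the union of its boxes is. The following lemma is the technical core of the upper bound. It plays the role of \cite[XVII]{GM} (see also~\cite{DKMW}).

\begin{lemma}\label{lem:tame}
For each $d$ there is a $d'$ with the following property. Consider a near-drawing of size $d$, where the induced tangle has order $d'$ and is respectful. Assume that at most $d$ vertices or faces are given as centres. Call a vertex far if it has distance above $d$ from all centres, and assume that each edge with a far vertex is tame and free. Then $G$ has a frame of size $d'$ that is drawn on the same surface, such that
\begin{enumerate}[label=(\alph*)]
\item its ordinary edges are edges of $P$ with the same boxes and far vertices only,
\item all boxes are $Z$-linked, for the set $Z$ of the frame,
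\item the face-width of $F^\circ$ is at least that of $P$ divided by $d'$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $D\geq d+2$ we put $a:=D+4$ and $n:=d(a+1)+2$ as well as $N:=a+n$. Repeatedly discard a centre that is close to another and increase $D$. We reach a bounded $D$ such that the balls of radius $D$ around the remaining centres cover the original balls, while these centres have distance above $10N$. We treat each remaining centre $z_0$ separately.

\emph{Concentric cycles.} Among the closed radial walks of length at most $2D$ with $z_0\in\ins(W)$, pick $W_0$ with maximal inside, and let $z$ be a vertex of $P$ on $W_0$. If two such walks are disjoint, their insides are nested, as they cannot cover the surface by (R1). So each point in the ball of radius $D$ is inside such a walk that meets $W_0$. Let the height of a vertex be half its distance from $z$ in the radial graph. For $0<j\leq N+1$, the closed faces at vertices of height below $j$ lie in a disc from (R2). By filling the holes of their union, we get nested discs $\Lambda_j$, bounded by cycles $C_j$ of vertices with height $j$. The discs for different centres are disjoint. The ball of radius $D$ lies in $\Lambda_{D+1}$. So all edges that meet $C_{a-2}$ or lie between $C_{a-2}$ and $C_{N+1}$ are tame.

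\emph{A minimal linkage.} Take a radial geodesic $z=v_0,\ldots,v_N$ with $v_j\in C_j$ for $j>0$, and slit $\Lambda_N$ along it. Add $S_{v_0},\ldots,S_{v_a}$ to $Z$. Let the graph $J$ consist of $C_N$, the outlines of the tame edges in $\Lambda_N$, and the skeletons of the other boxes in $\Lambda_N$. Here we delete $Z$ and split $v_j$ into $l_j$ and $r_j$ for $a<j\leq N$. The cycles $C_j$ provide a linkage of $n$ disjoint paths from $L=\{l_j\}$ to $R=\{r_j\}$.

In any such linkage, the path $Q$ from $l_N$ avoids $C_a$. Otherwise, continue it from its first vertex on $C_a$ along a geodesic towards $z$, until the slit is reached. This curve separates the other $l_j$ from $R$. By (N1), each of the other $n-1$ paths meets $S_v$ for a vertex $v$ on the geodesic, against the choice of $n$. So $Q$ is a path in the outline with tame vertices. No other path crosses it, and it ends in $r_N$.

Let $J_Q$ consist of $Q$ and the part of $J$ that it encloses, and choose a linkage with minimal $J_Q$. Write $Q=u_0\ldots u_l$. By minimality, $J_Q-u_j$ contains no linkage. So $J_Q$ has separations $(L_j,R_j)$ of order $n$ between $L$ and $R$ with $u_j\in L_j\cap R_j$, where $L_0=L$ and $R_l=R$. We can make them nested, by passing to $(\bigcup_{i\leq j}L_i,\bigcap_{i\leq j}R_i)$.

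\emph{The frame.} Each tame edge of $P$ inside $Q$, and each edge of $G$ in one of the other boxes inside $Q$, determines a clique of $J_Q$. Take the least $j>0$ such that $L_j$ contains this clique, and put the tame box or the edge into a new box $X_j$. Replace the part of $P$ inside $Q$ by rail edges $(u_{j-1},u_j)$ with boxes $X_j$. The other paths of the linkage can be assumed to be induced. By (N3) they become strands, which are cut by the sets $L_j\cap R_j$. Now undo the splitting, add $v_{a+1},\ldots,v_N$ to $Z$, and dissolve the at most $2n$ rail edges in which a path of the linkage has its first or last edge. Then (F1) and (F2) hold. Each arc of $Q$ belongs to a tame edge, which is ordinary or part of the corresponding $X_j$. An edge with at most three vertices cannot serve two disjoint connected sets. So (N3) yields (F3).

If there are ordinary edges, pick one $e^*$ of maximal arity, and refine so that its vertices become roots. Consider an ordinary $e$ and a set $S$ of fewer than $|e|$ vertices. By freeness, both $e\backslash S$ and $e^*\backslash S$ lie in the big component of the outline of $P$ without $S$. Around each centre, one of $C_{a-2},C_{a-1},C_a$ avoids $S$. So they are joined by a path in tame edges that avoids $S$. By Menger's theorem, disjoint such paths join all vertices of $e$ to $e^*$. This yields (P2).

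\emph{The remaining claims.} A tree of geodesics from $C_{N+1}$ to $z$ cuts $\Lambda_{N+1}$ into consecutive sectors. Each is bounded by a short noose, and it is small by (R1). If $Y_i$ is the union of the boxes in the first $i$ sectors, then $X_j\cap Y_i$ has bounded order by (N1). So $X_j$ is small, by induction on $i$. Its ports outside of $Z$ are joined to $Z\backslash V(X_j)$ along the rail and the strands. Hence it is $Z$-linked. For ordinary boxes we use the paths to $e^*$ and (N3), and for $X_*$ we have $\partial X_*\subseteq Z$. Finally, a noose for $F^\circ$ can enter the interior of $\Lambda_{N+1}$ only at vertices of $C_{N+1}$. Each passage is homotopic to a union of two geodesics. This yields (c).
\end{proof}

\begin{proposition}\label{prop:structure}
For all $t,m,r$ with $t>m$ there are $c,\theta$ with the following property. Let $G$ have $r$ roots and arities at most $m$, and consider a tangle $T\neq T_0$ of order at least $\theta$ that controls no $K_t$-minor in the skeleton. Then $G$ has a drawn frame of size $c$ with $Z$-linked boxes, in which $F^\circ$ has face-width at least $k_g$ for its genus $g$.
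\end{proposition}
\begin{proof}
Enlarge each edge by many new vertices of its own. The tangle still controls no $K_t$-minor, and we apply (R5) to the new skeleton. Among the vertices that lie in $\Gamma_0$ or in two sets $Y_j$, cliques have bounded size. So each enlarged edge has a vertex outside of $Z$ and $\Gamma_0$ that lies in just one set $Y_j$ or small vortex. That set or vortex contains the entire edge, apart from $Z$, and we assign the edge to it.

Add the roots to $Z$. Each small vortex becomes an edge of $P$. A large one yields edges $\{w_j,w_{j+1}\}$ and $\{w_l\}$ for its sets $Y_j$, where we put $S_{w_j}:=\{w_j\}\cup(Y_{j-1}\cap Y_j)$ with $Y_0=\emptyset$. All other vertices have $S_v=\{v\}$, and they are tame unless they are roots. Where (N3) fails, we split the edge and its box between the two vertices. Boxes of edges without vertices go to $X_*$. This yields a near-drawing, whose non-tame vertices lie on a bounded number of faces.

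Move all components of $P$ but the big one to $X_*$. Let $d\geq 10$ bound the size and this number of faces. Suppose that some noose with fewer than $k_g\cdot d'$ vertices bounds no small disc. Delete its vertices $v$ from $P$, add the sets $S_v$ to $Z$, and cut the surface along the noose. The big component is then drawn with smaller genus. After boundedly many repetitions, the tangle is respectful of order $k_g\cdot d'$ for the current $d$.

Take the faces with the non-tame vertices as centres. If an edge $e$ with a far vertex is not free, then by Lemma~\ref{lem:noose} it lies inside a noose with fewer than $|e|$ vertices. Everything inside is tame. Merge it into a single edge on the vertices of the noose, and split this edge if (N3) fails. The tangle remains respectful, since each new noose corresponds to an old one with the same vertices. The numbers of ternary and binary edges decrease lexicographically. So we eventually reach the situation of Lemma~\ref{lem:tame}.
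\end{proof}

\section{Well quasi orders on surfaces}\label{sect:surfaces}

This section proves a variant of the main result of \cite[XIX]{GM} in $\B$. Paintings are compared as rooted hypergraphs, so that models need not respect the drawing.

\begin{theorem}\label{thm:paintings}
Paintings with labels in a wqo and with bounded genus, number of cuffs and number of roots form a wqo.
\end{theorem}
\begin{proof}
Orient the surface if possible, and orient the cuffs, in the same sense if possible. The colour of an edge consists of its arity, its label and a sign. For a ternary edge on an oriented surface, the sign tells us whether its vertices are in clockwise order. For a rail edge it tells us their order along the cuff. Otherwise it is constant. Colours form a wqo. A colour avoids a finite bad sequence if it lies above no entry. We regard proper extensions of bad sequences as smaller.

Fix the wqo for the ordinary edges. By main induction on $(g,\sigma,m)$, ordered lexicographically, we prove the following $\Pi^1_2$-statement: for any wqo of rail labels and any number of roots, the paintings of genus $g$ with $m$ cuffs whose ordinary colours avoid $\sigma$ form a wqo. In the step, fix the rail labels. We divide the rail edges into segments, each of which is an interval on a cuff that is not interrupted by pins. Each segment comes with a bad sequence that its colours avoid (initially empty). We use side induction on the multiset of these sequences, and then on the number $r$ of roots.

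Two remarks will be used repeatedly. First, (P1) and (P2) are preserved when we pass to a piece or split vertices, if all boundary vertices and copies become roots. Secondly, assume that the result is drawn with boundedly many roots, and that the rail edges lie on boundedly many faces. Each component contains a root, so each face has boundedly many boundary walks. Thin strips along these walks provide a bounded number of cuffs.

Consider an infinite bad sequence. We may assume that the surface and the arrangement of pins and segments around the oriented cuffs are constant. Let $H$ be the first member and $(G_i)$ the rest. Let $s$ be the sum of $m,r$ and all arities in $H$, and take $\rho$ from (R3). Choose $d$ large with respect to $\rho,s,g$, and take $d'\geq d$ from Lemma~\ref{lem:tame}. Then choose $c$ and finally $\theta$ large enough for what follows.

By Lemma~\ref{lem:glue}(a) and the induction on $r$, we may assume that the $G_i$ are connected. We may also assume that they have face-width at least $d'(k_g+c+c^2)$. Otherwise we split along a short non-contractible noose, to get one or two paintings of smaller genus. If the boundary of a piece is joined to the roots by disjoint paths, we can prolong the pins along these paths. For order below $r$, such pieces thus form a good family. So Proposition~\ref{prop:tangle} applies. We may assume that the same case below occurs for all $i$, and we omit the index.

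In Cases 1 to 3 we find a small piece $X$ of bounded order. We let $Z$ contain $\partial X$ and the roots, so that $X$ is $Z$-linked, and we obtain $B$. To reach a contradiction with Lemma~\ref{lem:glue}(a), it suffices to show that the pieces $B\backslash X$ form a good family.

\emph{Case 1: The induced tangle of order $d'$ is not respectful.} Then $g>0$, and some noose with fewer than $d'$ vertices bounds a disc whose outside $X$ is small. The piece $B\backslash X$ is a painting on the sphere, and the main induction hypothesis applies.

\emph{Case 2: Two cuffs lie in faces at distance below $\rho$.} Take a walk $W$ that witnesses this. Let $X$ consist of the edges with all vertices in $\ins(W)$, and let $Z$ consist of the roots and the vertices on $W$. Each component of $E\backslash B$ meets $Z$. So there are arcs that join the two cuffs, and that join each vertex of $\partial(B\backslash X)$ to some cuff, while they meet $B\backslash X$ only in its boundary and in $W$. Reduce these arcs and the pins to a forest that forms no cycle with the cuffs and still joins two of them. Cut along this forest, which splits boundedly many vertices into boundedly many copies. The thickened forest and the old cuffs form fewer than $m$ new cuffs, to which all copies can be pinned. Again, the main induction hypothesis applies.

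For the remaining cases, we try to choose images for the rail edges of $H$. Call $I\subseteq E^+$ independent if each small superset has order at least $|V(I)|$. Then $V(I)$ is free. By Proposition~\ref{prop:tangle}(a), we can start with $I=\{e_0\}$. An edge can be added to $I$ if it avoids $V(I)$ and independence is preserved. Go through each segment of $H$ in order. For an edge of colour $q$, choose the next edge in the corresponding segment of $G$ that has colour at least $q$ and can be added.

\emph{Case 3: This process gets stuck.} Let $I$ be the final set and $n:=|V(I)|$. An edge that could not be added at an earlier stage cannot be added to $I$. We show that all rail edges that cannot be added lie in one small set of order at most $4n$. Let $Y_0$ be the largest small superset of $I$ with order $n$. Each such edge outside of $Y_0$ lies in a maximal small superset $Y$ of order $n+1$. By submodularity, these sets $Y$ contain $Y_0$, and any two intersect in $Y_0$. Each vertex of $\partial Y_0$ lies on at most two rail edges and is missing from at most one $\partial Y$. Apart from $3n$ exceptions, we thus have $\partial Y_0\subseteq\partial Y$, while no rail edge in $Y\backslash Y_0$ meets $V(Y_0)$. By (P1), a maximal path of rail edges in such a set $Y\backslash Y_0$ would contribute two more vertices to $\partial Y$. So only the exceptions are needed, and their union with $Y_0$ has order at most $4n$.

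Remove $e_0$ from this set, and let $X$ consist of the components that contain an edge of the segment where we got stuck. Let $Z$ consist of $\partial X$ and the roots. The segment splits into at most $s$ intervals, such that for each of them, $X$ contains all its edges above some colour from the corresponding segment of $H$. Cut along a forest as in Case 2, but without joining cuffs. This forest can run through removed edges, and leave the cuffs only at pins and in the given segment. So the other segments stay intact. The given one is replaced by boundedly many segments with longer bad sequences. The side induction hypothesis applies.

If none of these cases occurs, we note that each ordinary edge at distance at least $\rho$ from all cuffs is free (we may assume $\rho\geq 10$). Otherwise, a path from (P2) would avoid the separator, and Lemma~\ref{lem:noose} would place the edge close to a cuff.

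\emph{Case 4: For the colour $q$ of some ordinary edge of $H$, there are no $s$ ordinary edges of colour at least $q$ with distance at least $2\rho$ from each other and the cuffs.} View $G$ as a near-drawing of itself, with $S_v=\{v\}$, in which all vertices but the roots are tame. As centres we take the faces of the cuffs and a maximal family of edges as in the case assumption. Lemma~\ref{lem:tame} yields a frame whose ordinary edges are original and avoid $\sigma^\frown q$. Proposition~\ref{prop:tangle}(b) provides pieces $B_i$ for its sets $Z_i$. The paintings $F_i^*$ from Lemma~\ref{lem:lift} form a wqo, by the main induction hypothesis with new rail labels. By Lemmas~\ref{lem:lift} and~\ref{lem:order}, infinitely many $B_i$ form a good family, which is a contradiction.

If no case occurs, we have images for the rail edges of $H$. We can also choose images of at least the same colour for the ordinary edges, at distance at least $\rho$ from each other and the cuffs. Take a disc within each chosen ordinary edge. For each cuff, take a disc that touches its roots and the vertices of its chosen rail edges in their order. Since arrangements and signs agree, a homeomorphism sends the corresponding discs for $H$ to these. Shrink the discs for $H$, so that its vertices become disjoint trees. Now (R3) yields $H\leq G$, against the badness of the sequence.
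\end{proof}

\section{Bar induction on labels}\label{sect:bar}

We now treat tangles that control large clique minors, as in \cite[XXIII]{GM}. The following lemma hides certain edges within edges of smaller arity. It is the counterpart of observation (B) in Section~\ref{sect:lower}.

\begin{lemma}\label{lem:hide}
Let $Z$ contain the roots, and consider a tangle of order above $2j+|Z|$. Assume that each edge in some set lies in a small piece $W$ with $|\partial W\backslash Z|<j$. Then this set is covered by disjoint $Z$-linked pieces $D$ with $|\partial D\backslash Z|<j$, such that any partition of $\partial D\backslash Z$ is realized by disjoint connected sets in the skeleton of $D$ without~$Z$.
\end{lemma}
\begin{proof}
The function $W\mapsto|\partial W\backslash Z|$ is symmetric and submodular. For each given edge $e$, let $D(e)\ni e$ be a small piece that minimizes it, and subject to this is minimal. Such a piece is $Z$-linked. For $e'\in D(e)$, submodularity yields $D(e')\subseteq D(e)$. If neither piece contains the other edge, the same argument with the two differences shows that they are disjoint. So we can take the maximal pieces $D(e)$. By Menger's theorem, disjoint paths in $D(e)$ join $\partial D(e)\backslash Z$ to $e$ and avoid $Z$. As $e$ is a clique in the skeleton, any partition can be realized.
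\end{proof}

If all other edges are labelled, we obtain a frame without rails. The other edges are original, each $D$ is the box of an edge on $\partial D\backslash Z$, and the pieces with $\partial D\subseteq Z$ form $X_*$. In the following proof, the number of bar inductions depends on $m$.

\begin{theorem}\label{thm:arity}
For each fixed $m$, the theory $\B$ proves: hypergraphs with a bounded number of roots, whose edges have arity at most $m$ and labels in a wqo, form a wqo.
\end{theorem}
\begin{proof}
A counterexample consists of wqos $Q_m,\ldots,Q_1$, a number $r$ and an infinite bad sequence with $r$ roots, in which edges of arity $j$ have labels in $Q_j$. Write $Q(q):=\{x\in Q\,|\,q\not\leq x\}$. If there is a counterexample, then $\Pi^1_2$-bar induction over bad sequences yields a $Q_m$ that occurs in one, while no $Q_m(q)$ with $q\in Q_m$ does. Keep $Q_m$ fixed and choose $Q_{m-1}$ in the same way, and so on. Finally choose $r$ minimal. Let $H$ be the first member of the bad sequence and $(G_i)$ the rest. Let $s$ be the sum of $r$ and all arities in $H$, and put $t:=2s+m+1$. By the choice of $r$, Proposition~\ref{prop:tangle} applies, for $c$ and $\theta$ that are large with respect to $t$.

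First assume that infinitely many $T_i$ control no $K_t$-minor. Take the frames from Proposition~\ref{prop:structure}, with no original edges, and the pieces $B_i$ for their sets $Z_i$. Theorem~\ref{thm:paintings} and Lemmas~\ref{lem:lift} and~\ref{lem:order} yield a contradiction.

So assume that each $T_i$ controls a $K_t$-minor. As in the previous section, start with $I=\{e_0\}$. For each edge of $H$, try to add an edge of the same arity with at least the same label. If we succeed, (R6) yields $H\leq G_i$. So we get stuck, and we may assume that this always happens at the same arity $j$ and label $q$.

For a small set $Y$, let $\overline Y$ be the largest among its small supersets of minimal order. The following is a form of the bound on important separators from~\cite{Marx}.

\begin{claim}
For each $n$ and each small $I$ of bounded order, there is a set $Z$ of bounded size such that $I\subseteq Y=\overline Y$ and $f(Y)\leq f(\overline I)+n$ entail $|\partial Y\cap Z|\geq f(\overline I)$.
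\end{claim}

We have $\overline I\subseteq Y$ by submodularity, with equality for $n=0$. For each $v\in\partial\overline I$, fix an edge $e_v\notin\overline I$ at $v$. If $v$ does not lie in $\partial Y$, then $Y$ contains $I_v:=\overline I\cup\{e_v\}$, and we have $f(\overline{I_v})>f(\overline I)$. So we can take the union of $\partial\overline I$ and the sets for all $I_v$ and $n-1$. This proves the claim.

Apply the claim with $n=j-1$, and add the roots to $Z$. Let $e$ have arity $j$ and label at least $q$. As it cannot be added, $Y:=\overline{I\cup\{e\}}$ has order below $f(\overline I)+j$. We thus get $|\partial Y\backslash Z|<j$. So Lemma~\ref{lem:hide} yields a frame in which no such edge is original, while all other new edges have arity below $j$. Take the pieces $B_i$ and the hypergraphs $F_i^*$ as before. Their labels lie in $Q_m,\ldots,Q_{j+1},Q_j(q)$ and in some wqos for the lower arities. By the choice of $Q_j$, the $F_i^*$ form a wqo. Now Lemma~\ref{lem:lift} contradicts Proposition~\ref{prop:tangle}(b).
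\end{proof}

\begin{theorem}\label{thm:upper}
For each fixed hypergraph $H$, the theory $\B$ proves that the hypergraphs without minor $H$ form a wqo. The proof is primitive recursive in $H$.
\end{theorem}
\begin{proof}
Let $n\geq 1$ bound the numbers of vertices and edges of $H$, and put $m:=n^2$. Given an infinite bad sequence, apply Proposition~\ref{prop:tangle} with $r=0$, $c=m$ and $Z_i=\emptyset$. Call an edge large if it lies in no small piece of order below $m$. Two large edges cannot be separated by fewer than $m$ vertices. Suppose that $e,e_1,\ldots,e_n$ are distinct and large. Menger's theorem then yields $m$ disjoint paths to $e$, of which $n$ start in each $e_j$. The unions of one path for each $e_j$ are connected through $e$, and they show that $H$ is a minor. So there are at most $n$ large edges.

Cover all other edges by Lemma~\ref{lem:hide}. Replace the $j$-th large edge by a unary edge with label $j$ at each of its vertices, where these labels are incomparable. We obtain frames with arities at most $m$. By Theorem~\ref{thm:arity} and Lemma~\ref{lem:lift}, infinitely many of the modified pieces $B_i$ form a good family. A model between modified pieces is also one between the original pieces. This contradicts Proposition~\ref{prop:tangle}(b).
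\end{proof}

\section{An ordinal analysis of bar induction}\label{sect:analysis}

In this section, we show that each application of $\Pi^1_2$-bar induction costs one factor $\Omega_\omega$. A direct embedding into an infinitary system would lose an exponential. To avoid this, we collapse after each inference, just above the current parameters. For a related analysis of $\omega$-models of $\Pi^1_1$-comprehension we refer to~\cite{RT}.

Let $\mathsf K$ be the following set theory, in the language of~\cite{Buchholz92} with a predicate $\Ad$. Its basic axioms are extensionality and the statements that each set in $\Ad$ is transitive, contains $\omega$ and satisfies pairing, union, and bounded separation and collection. These are universal closures of bounded formulas. We add the limit axiom $\exists y(\Ad(y)\land a\in y)$ and $\in$-induction for $\Pi_1$-formulas.

Provably in $\mathsf K$, a relation in an admissible set is well founded precisely if it has an ordinal ranking in that set (see~\cite{Jaeger} and the proof of \cite[Proposition~9.2]{FR}). This yields $\Pi^1_1$-comprehension and makes $\Pi^1_2$-formulas equivalent to $\Pi_1$-formulas. By induction on ranks, we see that $\mathsf K$ contains $\B$.

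We use the infinitary system of~\cite{Buchholz92}, a version of which is developed in \cite[Sections~7 and~8]{FR}. It has terms $a$ for the constructible sets, each with a stage $|a|$ and a finite set $k(a)$ of ordinals with maximum $|a|$. We only consider stages below $\Omega_\omega$. Let $\Theta\subseteq\Omega_\omega$ be finite, and let $\Delta$ be a sequent of bounded sentences whose ordinals lie in $\Theta$. We write $\Theta\vdash_\gamma\Delta$ if $\Delta$ has a derivation that is controlled by the operator $\mathcal H_\gamma[\Theta]$, with height and cut rank below $\Omega_\omega$. We write $\Theta\Vdash_\gamma\Delta$ if height and cut rank can be taken as $\Omega_{l+1}$, for the least $l$ with $\Theta\subseteq\Omega_l$. Both relations are monotone in $\Theta,\gamma,\Delta$. The following facts come from \cite[Sections~2 to~4]{Buchholz92}.
\begin{enumerate}[label=(B\arabic*)]
\item The relation $\vdash_\gamma$ is closed under cuts. An ordinal $\Omega_j$ that does not occur in $\Delta$ can be dropped from $\Theta$.
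\item We have $\Theta\vdash_0\Delta$ for each instance of a bounded sequent that follows from the basic axioms, and also for $\Ad(L_{\Omega_{l+1}})\land a\in L_{\Omega_{l+1}}$ with $|a|<\Omega_{l+1}$.
\item If we have $k(a)\subseteq\Theta$ and $\Theta\cup k(b)\Vdash_\gamma\Delta,b\notin a,A(b)$ for all terms with $|b|<|a|$, then we get $\Theta\vdash_\gamma\Delta,\forall x\in a.\,A(x)$.
\item For $\gamma\in\mathcal H_0[\Theta]$, the relation $\Theta\vdash_\gamma\Delta$ entails $\Theta\Vdash_{\gamma+\Omega_\omega}\Delta$.
\item If $A$ is a $\Sigma$-sentence with $\{\Omega_1\}\vdash_\gamma A^{L_{\Omega_1}}$ and $\gamma\in\mathcal H_0[\emptyset]$, then $A$ holds in the constructible stage $\psi_0(\gamma+\Omega_\omega)$.
\end{enumerate}
In (B3), the infinitary rule applies because all premises have the same bound $\Omega_{l+1}$. Fact (B4) is the collapsing theorem \cite[Theorem~4.8]{Buchholz92} at $\Omega_{l+1}$, whose condition on parameters holds due to $\Theta\subseteq\Omega_l$. For height $\alpha$ and cut rank $\mu$, it raises $\gamma$ to $\gamma+\omega^{\mu+\alpha}<\gamma+\Omega_\omega$. Fact (B5) is the same theorem at $\Omega_1$, followed by boundedness and soundness.

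Formulate $\mathsf K$ in a one-sided calculus. The axioms are the limit axiom and the bounded sequents from (B2). For bounded $A$, induction is the rule
\begin{equation*}
\text{from}\quad\Gamma,\ \exists y\exists\vec x\,(y\in a\land\neg A(y,\vec x)),\ \forall\vec x.\,A(a,\vec x)\quad\text{infer}\quad\Gamma,\ \forall\vec x.\,A(b,\vec x),
\end{equation*}
with eigenvariable $a$. By partial cut elimination, any provable bounded sequent has a proof that consists of $\Sigma_1$- and $\Pi_1$-formulas. We interpret such proofs in the spirit of Buchholz' $\Omega$-rule: a $\Sigma_1$-formula allows us to use any derivation of its negation.

\begin{definition}
An instance of a sequent $\Gamma$ substitutes terms for its free variables and for its unbounded universal quantifiers. It thus consists of a bounded sequent $\Gamma_0$ and of sentences $\exists\vec x.\,A_j(\vec x)$. We call $\Gamma$ valid at $n$ if the following holds for each instance, each bounded $\Delta$, each $\Theta$ that contains the ordinals of both, and each $\gamma\in\mathcal H_0[\Theta]$:
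\begin{equation*}
\Theta\cup k(\vec t\,)\Vdash_\gamma\Delta,\neg A_j(\vec t\,)\text{ for all $j$ and $\vec t$}\qquad\Rightarrow\qquad\Theta\Vdash_{\gamma+\Omega_\omega^n}\Delta,\Gamma_0.
\end{equation*}
\end{definition}

\begin{lemma}\label{lem:valid}
If $\Gamma$ has a proof of height $n$ that consists of $\Sigma_1$- and $\Pi_1$-formulas, then it is valid at $n+2$.
\end{lemma}
\begin{proof}
Bounded axioms are covered by (B2) and (B4). For the limit axiom, use the assumption with $t=L_{\Omega_{l+1}}$, and then (B2), (B1) and (B4). Now let the premises of a rule be valid at $n\geq 2$. Free variables that disappear are replaced by $L_0$. For rules that introduce or cut a bounded formula, we use (B1) to (B4) and reach $\gamma+\Omega_\omega^n+\Omega_\omega$. The rule for unbounded universal quantifiers does not change the instances. For an unbounded existential quantifier, the assumption for the conclusion includes the one for the premise, or it provides a bounded formula that we can cut.

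Consider a cut on $\exists\vec x.\,A(\vec x)$. One premise yields $\Theta\cup k(\vec t\,)\Vdash_{\gamma+\Omega_\omega^n}\Delta,\Gamma_0,\neg A(\vec t\,)$ for all $\vec t$. Apply the other one with $\Delta,\Gamma_0$ at the place of $\Delta$, to reach $\gamma+\Omega_\omega^n\cdot 2$.

For the induction rule, we put $\gamma(\xi):=\gamma+\Omega_\omega^n\cdot\xi$ and show
\begin{equation*}
\Theta\cup k(a,\vec t\,)\Vdash_{\gamma(|a|+1)}\Delta,\Gamma_0,A(a,\vec t\,)\quad\text{for all $\vec t$},
\end{equation*}
by induction on $|a|$. The induction hypothesis and (B3) allow us to derive the sequent $\Delta,\Gamma_0,\forall y\in a.\,A(y,\vec s\,)$ at $\gamma(|a|)$, for any $\vec s$. This ordinal lies in $\mathcal H_0[\Theta\cup k(a)]$. For any term $r$, we thus get
\begin{equation*}
\Theta\cup k(a,r,\vec s\,)\Vdash_{\gamma(|a|)+\Omega_\omega}\Delta,\Gamma_0,\neg(r\in a\land\neg A(r,\vec s\,))
\end{equation*}
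by (B2), (B1) and (B4). Now the validity of the premise yields the claim, due to $\gamma(|a|)+\Omega_\omega+\Omega_\omega^n=\gamma(|a|+1)$. In all cases we stay below $\gamma+\Omega_\omega^{n+1}$.
\end{proof}

\begin{theorem}\label{thm:analysis}
Assume that a primitive recursive tree is provably well founded in $\B$, extended by a true arithmetical sentence. Then its rank is below $\psi_0(\Omega_\omega^\omega)$.
\end{theorem}
\begin{proof}
Let the $\Sigma$-sentence $A$ assert that the arithmetical sentence fails or the tree has an ordinal ranking. Then $\mathsf K$ proves the bounded sequent $\neg\Ad(u),A^u$. Apply the lemma with $u=L_{\Omega_1}$ and $\gamma=0$. By (B2), (B1) and (B5), there is a ranking in the constructible stage $\psi_0(\Omega_\omega^n)$ for some $n$.
\end{proof}

\section{Hypergraphs, ordinals, and reflection}\label{sect:conclude}

It remains to derive the results that were stated in the introduction.

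\begin{proof}[\textbf{Proof of Theorem~\ref{thm:order-type}}]
By Theorem~\ref{thm:lower}, descending sequences in $\psi_0(\Omega_\omega^p)$ are mapped to bad sequences of hypergraphs. So the maximal order type is at least $\sup_p\psi_0(\Omega_\omega^p)=\psi_0(\Omega_\omega^\omega)$. Conversely, the tree of bad sequences that begin with a given $H$ has rank below $\psi_0(\Omega_\omega^\omega)$, by Theorems~\ref{thm:upper} and~\ref{thm:analysis}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
Any infinite descending sequence in $\psi_0(\Omega_\omega^\omega)$ lies below some $\psi_0(\Omega_\omega^p)$. The proof of Theorem~\ref{thm:lower} uses induction over finite objects only. So (i) implies (ii). By Theorem~\ref{thm:upper}, the base theory knows that $\B$ proves each instance of the $\Pi^1_1$-statement `no infinite bad sequence begins with $H$'. So (iii) implies (i).

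To derive (iii) from (ii), we formalize Section~\ref{sect:analysis} in the conservative extension $\mathsf{ATR}_0^{\mathsf{set}}$ of $\mathsf{ATR}_0$, as is done for the same infinitary system in~\cite{FR}. For a given proof, we only need the notations $\alpha<\Omega_\omega^n$ in $C_0(\Omega_\omega^n)$, for some $n$. They are well ordered by (ii), due to the embedding $\alpha\mapsto\psi_0(\Omega_\omega^n+\alpha)$. Derivability can thus be defined by primitive set recursion. Validity for $\gamma<\Omega_\omega^n$ becomes a bounded statement, so that the inductions in Lemma~\ref{lem:valid} are available. Any instance of a $\Pi^1_1$-formula asserts that a primitive recursive tree is well founded. If it is provable in $\B$, the argument for Theorem~\ref{thm:analysis} yields a ranking of this tree.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:separate}}]
The theory $\B$ contains $\mathsf{ATR}_0$. If it proved the hypergraph minor theorem, it would prove its own consistency, via the implications from (i) to (ii) to (iii). The second claim is Theorem~\ref{thm:arity} for $m=2$, with labels of vertices placed on unary edges.
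\end{proof}

\end{document}
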